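\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Khr}{\widetilde{\mathrm{Kh}}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\F}{\mathcal{F}}

\title{Khovanov homology of the $2$-cable bounds the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the width of the Khovanov homology of the $2$-cable of a knot is at least twice its Seifert genus. This one group determines knot Floer homology up to finitely many possibilities. Among knots of a given braid index, it determines the knot up to finitely many possibilities. Together with the Khovanov homology of the knot itself, it detects infinitely many knots.
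\end{abstract}

\maketitle

\section{Introduction}

A basic question about Khovanov homology \cite{Kh} is how much of the topology of a knot it controls. Write $K^n$ for the link formed by $n$ parallel copies of $K$, taken with the Seifert framing. Hedden \cite{H2} proved that the Khovanov homology of $K^2$ detects the unknot, and Kronheimer and Mrowka \cite{KM} later proved this for $K$ itself. A few more knots are now known to be detected \cite{BS1,BDLLS,BHS,BS2}. In each case the homology is small enough to force any knot sharing it to have small genus.

For a general knot, the known relation with the genus goes the other way: Rasmussen's invariant \cite{Ra} bounds it from below. Our aim is to bound it from above, for every knot.

Let $\Khr$ denote reduced Khovanov homology, with homological grading $h$ and quantum grading $q$, and put $\delta=q/2-h$. The \emph{width} of a link is $w(L)=\delta_{\max}-\delta_{\min}+1$, where $\delta_{\max}$ and $\delta_{\min}$ are the extreme $\delta$-gradings in which $\Khr(L)$ is non-zero. We write $g(K)$ for the Seifert genus and $\HFK(K)$ for knot Floer homology.

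\begin{theorem}\label{thm:main}
For every knot $K\subset S^3$,
$$2g(K)\le w(K^2)\qquad\text{and}\qquad \dim\HFK(K)\le \tfrac12\dim\Khr(K^2)+1 .$$
Moreover, only finitely many bigraded groups occur as $\HFK(K)$ among the knots $K$ with a given bigraded group $\Khr(K^2)$.
\end{theorem}

The first inequality is optimal up to an additive constant: the torus knot $T_{2,2g+1}$ has $2g\le w(K^2)\le 2g+2$ (Remark \ref{rem:upper}).

Dowlin's spectral sequence \cite{Do} from Khovanov homology to knot Floer homology remembers only the $\delta$-grading. It therefore loses the Alexander grading, which is the one that records the genus. The idea of the proof is that cabling restores this information. The $\delta$-grading on the Floer homology of a highly twisted $2$-cable is the \emph{Maslov} grading of $K$, and the top and bottom groups of $K$ have Maslov gradings $2g(K)$ apart. Untwisting the cable can remove Khovanov homology from only one $\delta$-grading, and there the loss can be counted.

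Infinitely many knots can share their Khovanov homology \cite{W1,HW}. For the $2$-cable, any such family must have unbounded braid index. Here $c(K)$ is the crossing number.

\begin{cor}\label{cor:braid}
If $K$ is a non-trivial knot of braid index $b$, then
$$\frac{c(K)}{2b-3}-b+1\ \le\ w(K^2)\ \le\ 2c(K)+1 .$$
In particular, only finitely many knots of braid index at most $b$ have a given $\Khr(K^2)$.
\end{cor}

With a few more cables the bound becomes exact detection for a large class of knots. Call a knot \emph{thin} if it has width one. Alternating knots are examples.

\begin{cor}\label{cor:thin}
Let $K_0$ be a knot and put $N=\max\{2,\lfloor w(K_0^2)/2\rfloor\}$. If $K$ is any knot with $\Khr(K^k)\cong\Khr(K_0^k)$ for $1\le k\le N$, then $K$ and $K_0$ have the same Alexander polynomial. If $K_0$ is thin, then $\dim\HFK(K,i)=\dim\HFK(K_0,i)$ for all $i$. In that case the two knots have the same genus, and one is fibered if and only if the other is.
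\end{cor}

Baldwin and Sivek \cite{BS2} showed that each pretzel knot $P(-3,3,2n+1)$ is detected by Khovanov homology together with the degree of the Alexander polynomial. The $2$-cable can replace the latter.

\begin{theorem}\label{thm:pretzel}
Let $P=P(-3,3,2n+1)$ with $n\in\Z$. If $\Khr(K)\cong\Khr(P)$ and $\Khr(K^2)\cong\Khr(P^2)$, then $K=P$.
\end{theorem}

One would like to know that the Khovanov homology of cables determines the genus of every knot, or determines every knot up to finite ambiguity. We prove neither statement in that generality.

Our arguments are short because they rest on strong earlier theorems, chiefly Dowlin's spectral sequence and Hedden's formula for the Floer homology of twisted cables \cite{H1}. That cabling makes knot Floer homology thick was observed by Dey \cite{De}; see also the cabling formula of Hanselman and Watson \cite{HaW}. Controlling width along a twist region by the skein sequence is a standard device, used for instance by Watson \cite{W2}. To our knowledge, the graded inequality of Proposition \ref{prop:graded} and the resulting genus bound are new.

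\section{Proof of Theorem}

\noindent Coefficients are in $\Q$ unless we say otherwise. The symbol $[\,\cdot\,]$ is $1$ if the enclosed statement holds and $0$ if it does not.

\medskip

We begin with the facts we use about knot Floer homology \cite{OS1,OS3}. A knot $K$ of genus $g$ filters the complex $\widehat{CF}(S^3)$ by subcomplexes
$$\dots\subset\F_{j-1}\subset\F_j\subset\cdots,\qquad \HFK_M(K,j)=H_M(\F_j/\F_{j-1}).$$
The total homology $\widehat{HF}(S^3)$ is $\Q$, in Maslov degree $0$. There is a symmetry
\begin{equation}\label{eq:sym}
\HFK_M(K,j)\cong\HFK_{M-2j}(K,-j).
\end{equation}
The group $\HFK(K,j)$ vanishes for $|j|>g$ and is non-zero for $j=g$ \cite{OS2}. (For rational coefficients, see Theorems 1.4 and 1.5 of \cite{Ju}.) Thus $\F_j$ is acyclic for $j<-g$, and $H_*(\F_j)\to\widehat{HF}(S^3)$ is an isomorphism for $j\ge g$. The least $j$ for which this map is onto is $\tau=\tau(K)$. It changes sign under mirroring.

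Define
$$R_m(j)=\ker\bigl(H_m(\F_j)\to\widehat{HF}_m(S^3)\bigr),\qquad a_m=\sum_{j\in\Z}\dim R_m(j).$$
The sum is finite, since $R_m(j)=0$ unless $-g\le j<g$. By construction,
\begin{equation}\label{eq:split}
\dim H_m(\F_j)=\dim R_m(j)+[m=0]\,[j\ge\tau].
\end{equation}

Let $L_t$ be obtained from $K^2$ by inserting $t\ge0$ positive half twists between its two strands. Then $L_0=K^2$, and $L_{2n+1}$ is the $(2,2n+1)$-cable knot. We need two further theorems.

\smallskip
\noindent\textbf{(A)} \emph{Hedden \cite[Theorem 1.2]{H1}.} For all large $n$, the knot $L_{2n+1}$ has genus $2g+n$. Its Floer homology in non-negative Alexander gradings is given, for $j\ge -g$, by
\begin{align*}
\HFK_M(L_{2n+1},\,n-2j)&\cong H_{M+2j}(\F_j),\\
\HFK_M(L_{2n+1},\,n-2j-1)&\cong H_{M+2j+1}(\F_j).
\end{align*}

\noindent\textbf{(B)} \emph{Dowlin \cite{Do}.} For every knot $J$ there is a spectral sequence from $\Khr(J)$ to the knot Floer homology of the mirror of $J$, respecting relative $\delta$-gradings. Write $\HFK^{\,d}(J)$ for the summand on which the Maslov grading minus the Alexander grading equals $d$. It follows that there are a sign $\epsilon$, fixed by conventions, and a constant $\kappa$ depending on $J$, such that
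$$\dim\HFK^{\,d}(J)\le\dim\Khr^{\,\epsilon d+\kappa}(J)\qquad\text{for all } d .$$

\smallskip
The main step is the following graded inequality. Since $K^2$ has linking number zero, the gradings on $\Khr(K^2)$ do not depend on how it is oriented.

\begin{prop}\label{prop:graded}
For every knot $K$ and every $m\in\Z$,
$$\dim\Khr^{\,\epsilon m-1/2}(K^2)\ \ge\ 4a_m-4\tau\,[m=0].$$
\end{prop}

\noindent\textbf{Proof.} We first compute the Floer homology of the twisted cable. Take $n=2p+1$, with $p\ge g$ large enough for (A) to apply.

In either line of (A), a class in $H_m(\F_j)$ gives a class of $L_{2n+1}$ whose Maslov grading minus Alexander grading is $m-n$. The symmetry \eqref{eq:sym} preserves this difference. Each $j$ with $-g\le j<p$ accounts for the four Alexander gradings $\pm(n-2j)$ and $\pm(n-2j-1)$. The value $j=p$ accounts for the three gradings $1,0,-1$, and $H_*(\F_p)$ is $\Q$ in degree $0$. Using \eqref{eq:split} and $4p+3=2n+1$, we obtain
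\begin{align}
\dim\HFK^{\,m-n}(L_{2n+1})&=4\sum_{j=-g}^{p}\dim H_m(\F_j)-[m=0]\notag\\
&=4a_m+(2n+1-4\tau)\,[m=0].\label{eq:floer}
\end{align}

Next we bound its Khovanov homology. For a pointed diagram $D$, let $C(D)$ be the reduced Khovanov complex before the overall grading shifts are applied. Let $H^d(D)$ be its homology in unshifted $\delta$-grading $d$. If $D$ has $n_+$ positive and $n_-$ negative crossings, the shifts are $-n_-$ in $h$ and $n_+-2n_-$ in $q$. The true grading is therefore $\delta=d+n_+/2$.

If $D_0$ and $D_1$ are the two resolutions of a crossing, there is an exact sequence
$$0\to C(D_1)\to C(D)\to C(D_0)\to0 .$$
The projection preserves $d$. The inclusion raises both $h$ and $q$ by one, so it lowers $d$ by $1/2$. Hence
\begin{equation}\label{eq:skein}
\dim H^d(D)\le\dim H^d(D_0)+\dim H^{d+1/2}(D_1).
\end{equation}

Let $E_0$ be a diagram of $K^2$ drawn as the boundary of a narrow band following $K$. Let $E_t$ be the diagram of $L_t$ obtained by adding $t$ crossings in a row along the band. Because the linking number is zero, $E_0$ has the same number $u$ of positive crossings whether its strands are oriented in parallel or in opposite directions. With the parallel orientation, $E_t$ has $u+t$ positive crossings.

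The $0$-resolution of one of the new crossings is $E_{t-1}$. The $1$-resolution cuts the band into a disk, so it is a diagram of the unknot. This unknot runs in opposite directions along the two edges of the band. The other $t-1$ new crossings are then negative, and the diagram has exactly $u$ positive crossings. Its homology is thus a single $\Q$, in unshifted grading $-u/2$, for every $t$. By \eqref{eq:skein},
$$\dim H^d(E_t)\le\dim H^d(E_{t-1})+\bigl[d=-(u+1)/2\bigr].$$
Inducting on $t$ and restoring the shifts gives
\begin{equation}\label{eq:kh}
\dim\Khr^{\,\delta+t/2}(L_t)\le\dim\Khr^{\,\delta}(K^2)+t\,[\delta=-1/2].
\end{equation}

Finally we compare the two. Put $t=2n+1$. By (B), \eqref{eq:floer} and \eqref{eq:kh}, there is a number $\delta_0$ such that, for all $m$,
\begin{equation}\label{eq:compare}
4a_m+(t-4\tau)\,[m=0]\ \le\ \dim\Khr^{\,\epsilon m+\delta_0}(K^2)+t\,[\epsilon m+\delta_0=-1/2].
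\end{equation}
We may take $n$ so large that $t-4\tau>\dim\Khr(K^2)$. The case $m=0$ of \eqref{eq:compare} then forces $\delta_0=-1/2$. The terms involving $t$ now cancel for every $m$, which leaves the stated inequality. \hfill$\square$

\bigskip
\noindent\textbf{Proof of Theorem \ref{thm:main}.}
Mirroring $K$ mirrors $K^2$ and negates all gradings in both homology theories. We may therefore assume that $\tau\le0$. Proposition \ref{prop:graded} then reads
\begin{equation}\label{eq:positive}
\dim\Khr^{\,\epsilon m-1/2}(K^2)\ \ge\ 4a_m+4|\tau|\,[m=0].
\end{equation}

For the first inequality we may assume $g\ge1$. Choose $M$ with $\HFK_M(K,g)\ne0$. We claim that the right side of \eqref{eq:positive} is positive for both $m=M-1$ and $m=M-2g$.

Consider the exact sequence
$$H_M(\F_{g-1})\to H_M(\F_g)\to\HFK_M(K,g)\to H_{M-1}(\F_{g-1})\to H_{M-1}(\F_g).$$
Here $H_*(\F_g)=\widehat{HF}(S^3)$, and the first map is onto because $\tau\le g-1$. It follows that $R_{M-1}(g-1)\cong\HFK_M(K,g)$, so $a_{M-1}>0$.

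At the other end, $\F_{-g-1}$ is acyclic, so \eqref{eq:sym} gives
$$H_{M-2g}(\F_{-g})\cong\HFK_{M-2g}(K,-g)\ne0 .$$
If this group maps to zero in $\widehat{HF}(S^3)$, then $a_{M-2g}>0$. If it does not, then $M-2g=0$ and $\tau=-g\neq 0$. In both cases the claim holds.

Thus $\Khr(K^2)$ has dimension at least $4$ in each of two $\delta$-gradings which differ by $2g-1$. This proves $w(K^2)\ge2g$.

For the second inequality we use the exact sequence of the pair $(\F_j,\F_{j-1})$. The kernel of $H_*(\F_{j-1})\to H_*(\F_j)$ lies in $R_*(j-1)$. The cokernel is spanned by the image of $R_*(j)$, together with one further class of degree $0$ when $j=\tau$. Therefore
\begin{equation}\label{eq:pair}
\dim\HFK_M(K,j)\le\dim R_M(j)+\dim R_{M-1}(j-1)+[M=0]\,[j=\tau].
\end{equation}
Summing over $M$ and $j$ and applying \eqref{eq:positive} gives
$$\dim\HFK(K)\le2\sum_m a_m+1\le\tfrac12\dim\Khr(K^2)+1 .$$

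It remains to prove finiteness. Let $B$ be the largest value of $|\delta|$ on the support of $\Khr(K^2)$. By \eqref{eq:positive}, $a_m=0$ when $|m|>B+1/2$. By \eqref{eq:pair}, $\HFK(K)$ is then supported in Maslov gradings $|M|\le B+3/2$. We have already bounded its Alexander gradings and its total dimension in terms of $\Khr(K^2)$. Only finitely many bigraded vector spaces satisfy these three bounds. \hfill$\square$

\begin{remark}\rm
Passing from $\Q$ to $\Z/2\Z$ cannot decrease the dimension of $\Khr$ in any bigrading. So Theorem \ref{thm:main} remains true if $\Khr(K^2)$ is taken with $\Z/2\Z$ coefficients. Over $\Z/2\Z$ the unreduced homology has twice the rank of the reduced homology \cite{Sh}. The proof therefore shows that the $2$-cable of a non-trivial knot has unreduced rank at least $16$, which recovers the theorem of \cite{H2}.
\end{remark}

\begin{remark}\label{rem:upper}\rm
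There is also an upper bound on $w(K^2)$. Suppose a link has a connected diagram with $c$ crossings, whose all-$0$ and all-$1$ resolutions have $s$ circles in total. Then its width is at most $(2+c-s)/2+1$ \cite{CKS}.

Take such a diagram of $K$, with $c\ge 1$. Its blackboard double has $4c$ crossings and $2s$ circles. Correcting the framing adds a row of $r$ crossings. If $r>0$, this leaves the circles of one extreme resolution unchanged. In the other it merges two circles and creates $r-1$ new ones. In all cases,
$$w(K^2)\le 2c+3-s .$$
Since $s\ge2$, we get $w(K^2)\le2c+1$. An alternating diagram has $s=c+2$, and then $w(K^2)\le c+1$. For $T_{2,2g+1}$ this is $2g+2$.
\end{remark}

\noindent\textbf{Proof of Corollary \ref{cor:braid}.}
The upper bound is Remark \ref{rem:upper}. For the lower bound we use Ito's quantitative form \cite{It} of the Birman--Menasco finiteness theorem \cite{BM}. It states that a knot of genus $g$ and braid index $b$ satisfies
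$$c(K)\le f(b)\,(2g-1+b),$$
where $f(2)=1$, $f(3)=5/3$, and $f(b)=2b-5$ for $b\ge4$. In each case $f(b)\le2b-3$, so Theorem \ref{thm:main} gives
$$c(K)\le(2b-3)\bigl(w(K^2)+b-1\bigr).$$
The last assertion follows because there are finitely many knots of bounded crossing number. \hfill$\square$

\bigskip
\noindent\textbf{Proof of Corollary \ref{cor:thin}.}
Write $\Delta_K(t)=\sum_i\alpha_it^i$ for the Alexander polynomial, normalized so that $\alpha_i=\alpha_{-i}$ and $\Delta_K(1)=1$. We first show:

\smallskip
\noindent$(*)$ \emph{The Jones polynomials of $K^1,\dots,K^k$ determine the sums $\sum_i\alpha_i\,i^{2l}$ for $0\le l\le k$.}
\smallskip

Let $J_n$ be the Jones polynomial colored by the $n$-dimensional representation, normalized to be $1$ on the unknot. By the cabling formula (see \cite{Kh2}), the given polynomials determine $J_1=1,J_2,\dots,J_{k+1}$.

The coefficient of $x^m$ in $J_n(e^x)$ is a polynomial in the Casimir eigenvalue, hence in $n^2$. By the Melvin--Morton--Rozansky theorem \cite{BG}, it has degree at most $m$ in $n$, and its coefficient of $n^m$ is the coefficient of $x^m$ in $1/\Delta_K(e^x)$. For $m\le2k$, such a polynomial is determined by its values at $n=1,\dots,k+1$. So we know $\Delta_K(e^x)$ through order $2k$, which is $(*)$.

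Now $K$ and $K_0$ both have genus at most $N$, by Theorem \ref{thm:main}. Their Alexander polynomials are therefore given by $\alpha_0,\dots,\alpha_N$. The sums in $(*)$ with $k=N$ determine these coefficients, because the Vandermonde matrix of $0^2,1^2,\dots,N^2$ is invertible. Hence $\Delta_K=\Delta_{K_0}$.

If $K_0$ is thin then so is $K$. By (B), each of $\HFK(K)$ and $\HFK(K_0)$ lies in a single $\delta$-grading. The graded Euler characteristic of $\HFK$ is the Alexander polynomial, so both have dimension $|\alpha_i|$ in Alexander grading $i$. These dimensions determine the genus \cite{OS2} and fiberedness \cite{Gh,Ni}. \hfill$\square$

\bigskip
\noindent\textbf{Proof of Theorem \ref{thm:pretzel}.}
We use the following from \cite{BS2}. The knot $P$ is thin, with $\Delta_P=-2t+5-2t^{-1}$. Any knot $K$ with $\Khr(K)\cong\Khr(P)$ whose Alexander polynomial has degree one is equal to $P$. So it suffices to show that $\Delta_K$ has degree one.

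The Jones polynomial determines the determinant, so $|\Delta_K(-1)|=9$. By (B), $\HFK(K)$ lies in a single $\delta$-grading, and it therefore has dimension $9$. Let $S$ be the multiset of Alexander gradings of a homogeneous basis. Then $S=-S$ and $\Delta_K=\pm\sum_{i\in S}(-t)^i$.

Since $\Delta_K(1)=1$, the numbers of even and odd elements of $S$ differ by one. By symmetry the number of odd elements is even. Hence the sign is $+$, and
$$S=\{0,\pm e_1,\pm e_2,\pm o_1,\pm o_2\},$$
with $0\le e_1\le e_2$ even and $1\le o_1\le o_2$ odd.

In the spectral sequence from $\HFK(K)$ to $\widehat{HF}(S^3)$, the $r$-th differential lowers the Maslov grading by $1$ and the Alexander grading by $r$. As there is only one $\delta$-grading, only the first differential can be non-zero. Its homology is one-dimensional. Consequently, all but one of the elements of $S$ can be matched in pairs of consecutive integers.

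Applying $(*)$ with $k=2$ to $K$ and $P$ gives
\begin{equation}\label{eq:moments}
e_1^2+e_2^2+2=o_1^2+o_2^2,\qquad e_1^4+e_2^4+2=o_1^4+o_2^4 .
\end{equation}
Put $x_i=e_i^2$ and $y_i=o_i^2-1$, and let $\sigma=y_1+y_2$. Then \eqref{eq:moments} becomes
$$x_1+x_2=\sigma,\qquad x_1^2+x_2^2=y_1^2+y_2^2+2\sigma .$$

Suppose that $\sigma>0$. The pair $(x_1,x_2)$ has the same sum as $(y_1,y_2)$ and a larger sum of squares, so $x_1<y_1$ and $x_2>y_2$. The first of these inequalities gives $o_1\ge3$. The second gives $e_2\ge o_2+1$, by parity.

Since $o_1\ge3$, the element $0$ of $S$ is adjacent to no odd element, so it is the unmatched one. Then $e_1$ is matched, and so $e_1\ge o_1-1$. But now
$$e_1^2+e_2^2\ \ge\ (o_1-1)^2+(o_2+1)^2\ \ge\ o_1^2+o_2^2+2,$$
which contradicts \eqref{eq:moments}.

Hence $\sigma=0$. This means that $e_1=e_2=0$ and $o_1=o_2=1$, so $\Delta_K=-2t+5-2t^{-1}$, as required. \hfill$\square$

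\end{document}
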